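\documentclass{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathrm{II}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sech}{\operatorname{sech}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{A complete embedded minimal surface in a slab of $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textsc{Abstract.} We construct a complete, connected, embedded minimal surface in $\R^3$ which lies between two parallel planes and is not proper. Thus the properness and half-space theorems of Colding--Minicozzi \cite{CM08} for embedded surfaces fail without an assumption on the topology. The example is doubly periodic and has polynomial intrinsic area growth, whereas quadratic intrinsic area growth forces properness by a theorem of Florit-Simon \cite{Flo26}.

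\section{Introduction}

Let $\Sigma\subset\R^3$ be an embedded minimal surface, that is, the image of an injective minimal immersion. It is \emph{complete} if its induced metric is complete, and \emph{proper} if compact subsets of $\R^3$ have compact preimage. We write $B_R^\Sigma(p)$ for its intrinsic balls, and $(x,y,z)$ for the coordinates of $\R^3$.

Our main result is that completeness and embeddedness together do not imply properness:

\begin{theorem}\label{thm:main}
There is a complete, connected, smoothly embedded minimal surface $\Sigma\subset\{|z|<1\}\subset\R^3$ with
$$\overline\Sigma=\Sigma\cup\{z=1\}\cup\{z=-1\}.$$
In particular, $\Sigma$ is neither flat nor proper.

Moreover, $\Sigma$ is properly embedded in the open slab and invariant under two independent horizontal translations. There are $p\in\Sigma$ and $\Lambda,\kappa<\infty$ with $|B_R^\Sigma(p)|\le\Lambda R^\kappa$ for all $R\geq1$.
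\end{theorem}

\begin{remark}
By \cite{Flo26}, a complete connected minimal immersion with bounded intrinsic area density is proper, in any dimension and codimension. For surfaces this is the case $\kappa=2$. Theorem \ref{thm:main} shows that an arbitrary polynomial bound is not enough, even for embedded surfaces in $\R^3$. Our example has infinite extrinsic area in every ball which meets $\{|z|=1\}$.
\end{remark}

The question of when the intrinsic geometry of a minimal surface controls its extrinsic geometry goes back to Calabi \cite{Cal66}. He conjectured that a complete minimal surface in $\R^3$ is unbounded and that, unless it is flat, it has unbounded projection onto every line. The embedded case was raised by Yau \cite{Yau00}; see \cite{MP11} for a survey. The previous results are as follows.
\begin{itemize}
\item For immersions both conjectures are false. Jorge--Xavier \cite{JX80} found a complete nonflat example in a slab, and Nadirashvili \cite{Nad96} found one in a ball.
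\item A connected proper minimal surface in a half-space is a plane, by Hoffman--Meeks \cite{HM90}.
\item Complete embedded minimal surfaces of finite topology are proper, by Colding--Minicozzi \cite{CM08}. Hence both conjectures hold for them.
\item Properness was extended to positive injectivity radius by Meeks--Rosenberg \cite{MR06}, and to finite genus with countably many ends by Meeks--P\'erez--Ros \cite{MPR21}.
\item Aryan--McWeeney \cite{AM26} recently constructed complete, embedded, non-proper minimal hypersurfaces in $\R^{n+1}$ for every $n\geq3$.
\end{itemize}
To our knowledge, the original case of embedded surfaces in $\R^3$ with unrestricted topology had remained open. Theorem \ref{thm:main} disproves both properness and Calabi's second conjecture in this case. It does not give a bounded example, and it says nothing about finite genus.

The construction starts from a balanced network of almost horizontal segments in the $(x,z)$-plane. From time to time a segment splits into two, each with about half the slope. The slopes tend to zero so fast that the network has finite height, while every divergent path in it has infinite length. We multiply the network by the $y$-axis and replace each vertex by a small saddle tower.

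The periods of the towers must tend to zero, so the older towers destroy the symmetry of the newer ones. We control this by comparing two rates. The $m$-th generation of towers degenerates only like $2^{-Cm}$. On the other hand, it takes a length of order at least $(4/3)^m$ to cross that generation, and perturbations which break its symmetry decay exponentially in this length.

\begin{remark}
We associate with Traizet \cite{Tra12} the idea of seeking a non-proper example by stacking almost horizontal layers joined by more and more necks. The example obtained there has unbounded curvature but is proper. Desingularisation by Scherk towers is due to Traizet \cite{Tra96} and Kapouleas \cite{Kap97}. Karcher's towers \cite{Kar88} were glued along planar graphs by Chen--Traizet \cite{CT}. Counting Jacobi eigenvalues by cutting the Gauss image along great circles follows Montiel--Ros \cite{MR91}, and our weighted estimate is of Agmon type. We do not use any of these gluing theorems, because we need bounds that survive as the angles and the periods degenerate.
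\end{remark}

\section{Proofs}

Throughout, $C$ and $c$ denote positive absolute constants, which may change from line to line. For a normal field $u$ on a surface $S$ we put
$$Q_S(u)=\int_S|\nabla u|^2-|\II|^2u^2,\qquad \|u\|_S^2=\int_S|\nabla u|^2+u^2,$$
and we write $Q_S(u,v)$ for the associated bilinear form. On two-sided pieces we identify normal fields with functions.

\subsection{Saddle towers}

We use two saddle towers, with $2k$ wings for $k\in\{2,3\}$. Both depend on a small angle $\theta>0$ and are generated by
\begin{equation}\label{eq:W}
X(w)=\lambda\operatorname{Re}\int_0^w\big(1-\zeta^2,\ i(1+\zeta^2),\ 2\zeta\big)\frac{w^{2k-4}\,dw}{\prod_{j=1}^k(w^2-p_j^2)},\qquad \operatorname{Im}w\geq0.
\end{equation}
The unit normal is $\nu=(\nu_x,\nu_y,\nu_z)=(2\operatorname{Re}\zeta,2\operatorname{Im}\zeta,|\zeta|^2-1)/(1+|\zeta|^2)$.

For $k=2$ (Scherk's tower) take $\zeta=w$, $p_1=\tan\frac\theta2$ and $p_2=\cot\frac\theta2$.

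For $k=3$ (the splitting tower) take $\theta_1<\theta_2$ with
\begin{equation}\label{eq:bal}
\sin\theta_1=t\sin\theta,\qquad \sin\theta_2=(1-t)\sin\theta,\qquad t\in[0.41,0.45].
\end{equation}
Put $(\zeta_1,\zeta_2,\zeta_3)=(-\cot\frac{\theta_2}2,\tan\frac{\theta_1}2,\cot\frac\theta2)$ and $r_j=(1+\zeta_j^2)^{-1}$. There are unique $\mu,\alpha,\beta>0$ with
$$2\sinh\alpha=\mu r_3,\qquad 2\sinh\beta=\mu r_1,\qquad 2\sinh(\alpha+\beta)=\mu r_2.$$
Indeed, given the first two equations, the third reads $r_1\cosh\alpha+r_3\cosh\beta=r_2$, and $r_1+r_3<r_2$. Set $(p_1,p_2,p_3)=(e^{-\alpha},1,e^\beta)$. The vectors $(p_j)$ and $(1/p_j)$ span the plane $r_1\xi_1-r_2\xi_2+r_3\xi_3=0$, which contains $(\zeta_j)$ by \eqref{eq:bal}. We can therefore choose
$$\zeta(w)=Aw-B/w\qquad\text{with}\qquad\zeta(p_j)=\zeta_j.$$
As $\theta\to0$ we have $\mu r_1r_3\to1$, and hence
\begin{equation}\label{eq:asym}
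A\sim\theta/2,\qquad B\sim\theta_2/2,\qquad p_1\sim B^2,\qquad p_3\sim A^{-2},\qquad 3/2\le A/B\le2.
\end{equation}

In both cases the residues of the second component of \eqref{eq:W} have equal moduli, and their signs alternate along the real axis. We choose $\lambda>0$ to make these moduli equal to $1$. Then $X$ maps the $2k$ boundary arcs alternately into two planes $\{y=\mathrm{const}\}$ at distance $\pi$. Reflecting in these planes gives a complete minimal surface of period $2\pi$ in $y$. It is symmetric in $\{x=0\}$. For $k=2$ it is also symmetric in a horizontal plane, which we take to be $\{z=0\}$. Its wings point in the $(x,z)$-directions
$$(\pm\cos\theta,\pm\sin\theta)\quad(k=2),\qquad(\pm\cos\theta,-\sin\theta),\ (\pm\cos\theta_1,\sin\theta_1),\ (\pm\cos\theta_2,\sin\theta_2)\quad(k=3).$$
These directions turn monotonically along the real axis. By the Rad\'o--Kneser--Choquet theorem, the conjugate of \eqref{eq:W} is thus the Jenkins--Serrin graph over a strictly convex equilateral $2k$-gon. Our surface is the corresponding saddle tower, which is embedded \cite{Kar88}.

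The coefficients in \eqref{eq:W}, and the spherical distances between the poles, lie between $\theta^C$ and $\theta^{-C}$. It follows that $|\II|\le\theta^{-C}$. Outside a cylinder of radius $\theta^{-C}$ about the $y$-axis, the tower consists of $2k$ graphs over half-planes, whose planes pass within $\theta^{-C}$ of that axis. At distance $r$ from the axis, the graph functions and their derivatives are $O(e^{-r/2})$. Inside the cylinder, one period has area and intrinsic diameter at most $\theta^{-C}$.

Let $P$ be the half period \eqref{eq:W} if $k=2$, and its part $\operatorname{Re}w\geq0$ if $k=3$. The real boundary arcs of $P$ form two sets $E$ and $O$, one in each of the two planes. For $k=3$ we take
$$E=(p_1,1)\cup(p_3,\infty),\qquad O=(0,p_1)\cup(1,p_3).$$
Let $\K=\operatorname{span}(\nu_x,\nu_z)$ for $k=2$, and $\K=\operatorname{span}(\nu_z)$ for $k=3$. On $P$ we use the conformally invariant norm $\|u\|_*^2=\int_P|\nabla u|^2+|\II|^2u^2$.

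\begin{lemma}[Three boundary problems]\label{lem:cell}
For $\theta$ small, the following hold for functions on $P$ with $\|u\|_*<\infty$.
\begin{itemize}
\item[(N)] On a subspace of codimension $k-1$, we have $Q_P(u)\geq\theta^C\dist_*(u,\K)^2$.
\item[(E)] On a subspace of codimension $1$ of the functions vanishing on $E$, we have $Q_P(u)\geq\theta^C\|u\|_*^2$.
\item[(O)] On a $(k-1)$-dimensional space of functions vanishing on $O$, we have $Q_P(u)\le-\theta^C\|u\|_*^2$.
\end{itemize}
\end{lemma}

\begin{proof}
In the metric pulled back by the Gauss map, $Q_P(u)=\int|\nabla u|^2-2u^2$. The Jacobi field $\nu_y$ is positive inside $P$ and vanishes on $E\cup O$. In this metric,
\begin{equation}\label{eq:bump}
Q_P(\nu_y)=0,\qquad Q_P(\nu_y,b)=-\int_{E\cup O}b.
\end{equation}
Each of $E$ and $O$ contains an arc of length at least $c\theta$. Thus an element of $\K$ is bounded by $\theta^{-C}$ times its trace on either set.

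If $k=2$, then $P$ is a hemisphere, with Neumann eigenvalues $0,2,2,6,\dots$. This gives (N) for functions of mean zero, and (E) follows by the trace inequality. For (O) take $\nu_y+\theta^Cb$, where $b\geq0$ is a bump function centred on $E$, and use \eqref{eq:bump}.

Let now $k=3$. The arc $|w|=\sqrt{B/A}$ cuts $P$ into two quarter spheres. Each has Neumann eigenvalues $0,2,6,\dots$, with second eigenfunction $\nu_z$. If $u$ has mean zero on both, then $Q_P(u)$ controls the distance from $u$ to a multiple of $\nu_z$ on each. Taking traces on the common arc, whose length is comparable to $\theta$, we control the difference of the two multiples. This proves (N).

\smallskip\noindent\emph{Step 1: an approximate Jacobi field.} In this step we only assume $1/2\le A/B\le2$. Write $\log w=t+i\varphi$ with $0<\varphi<\pi/2$; for the rest of this proof $t$ denotes this coordinate. Then
$$Q_P(u)=\int|\nabla u|^2-Vu^2,\qquad V=\frac{8|Aw+B/w|^2}{(1+|\zeta|^2)^2}.$$
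Put $s=\frac14\log\frac1\theta$, so that $\log B=-4s+O(1)$ and $\log p_1=-8s+O(1)$. We have
\begin{align*}
V&=(2+O(\theta^{1/2}))\sech^2(t-\log B)&&\text{for }t\le-s,\\
V&=(2+O(\theta^{1/2}))\sech^2(t+\log A)&&\text{for }t\geq s,\\
V&=O(\theta^{3/2}),\quad \nu_y=2(Ae^t+Be^{-t})\sin\varphi+O(\theta^{9/4})&&\text{for }|t|\le s+1,
\end{align*}
and the last expansion holds with derivatives.

Let $\Omega=\{t<s\}$, and let $I=\{\log p_1<t<0,\ \varphi=0\}$. For $v$ vanishing on $I$ put $[v]^2=\int_\Omega|\nabla v|^2$. The $L^2$ norm of $v$ on a cross-section, or on a unit boundary segment, at distance $d$ from $I$ is at most $C\sqrt{1+d}\,[v]$. Let $\chi(t)$ increase from $0$ to $1$ on $[-s-1,-s]$, and set
$$\Phi=(1-\chi)\nu_y+2\chi Be^{-t}\sin\varphi.$$
Then $(\Delta+V)\Phi$ vanishes for $t\le-s-1$, and equals $-2A(\chi''+2\chi')e^t\sin\varphi+O(\theta^{9/4})$ on the rest of $\Omega$. Integrating by parts gives
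\begin{align}
Q_\Omega(\Phi)&=2\pi AB+o(\theta^2),\label{eq:PhiPhi}\\
Q_\Omega(\Phi,v)&=-2B\int_0^se^{-t}v(t,0)\,dt-2B\int_{-\infty}^{\log p_1}e^{t-\log p_1}v(t,0)\,dt+o(\theta)[v].\notag
\end{align}
Here we used $p_1\sim B^2$ to evaluate $\partial_\varphi\nu_y$ on the arc $(0,p_1)$.

Consider the bounded harmonic function $v_+=\operatorname{Im}\big((1-\sqrt{1-w^2})/w\big)$ on the strip. On $\{\varphi=0\}$ it vanishes for $t<0$. For $t>0$ it has boundary value $\sqrt{1-e^{-2t}}$ and outward derivative $e^{-t}$. Its normal derivative vanishes on $\{\varphi=\pi/2\}$. Its gradient decays exponentially at both ends, and its Dirichlet energy is $\int_0^\infty e^{-t}\sqrt{1-e^{-2t}}\,dt=\pi/4$. Put $v_-(t,\varphi)=v_+(\log p_1-t,\varphi)$, $W_+=\{|t|<s\}$ and $W_-=\{|t-\log p_1|<s\}$. Then
\begin{equation}\label{eq:Phiv}
Q_\Omega(\Phi,v)=-2B\sum_\pm\int_{W_\pm}\nabla v_\pm\cdot\nabla v+o(\theta)[v].
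\end{equation}

\smallskip\noindent\emph{Step 2: proof of (E).} Let $u$ vanish on $E$. On $\Omega$ write $u=a\Phi+v$, with $\int v(\log B,\varphi)\sin\varphi\,d\varphi=0$. On $W_0=\{|t-\log B|<s\}$, expand $v$ in the functions $\sin((2j+1)\varphi)$. The coefficient $f$ of $\sin\varphi$ vanishes at $t=\log B$. Since $\tanh$ is a positive solution of $f''+2\sech^2\cdot f=0$ on the half-line, we have $\int2\sech^2(t-\log B)f^2\le\int f'^2$. The same integral is at most $2\int f^2$, hence at most $\frac23\int(f'^2+f^2)$. For the higher modes the corresponding constant is $\frac29$. Outside $W_0$ the integral of $Vv^2$ is $o(1)[v]^2$. With $W=W_+\cup W_-$, which is disjoint from $W_0$, we obtain from \eqref{eq:PhiPhi} and \eqref{eq:Phiv}
$$Q_\Omega(u)\geq2\pi ABa^2-2\sqrt{2\pi}\,B|a|\,\|\nabla v\|_{L^2(W)}+\int_W|\nabla v|^2+\frac13\int_{\Omega\setminus W}|\nabla v|^2-o(1)\big(\theta^2a^2+[v]^2\big).$$
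Since $A\geq\frac32B$, this is at least $c(\theta^2a^2+[v]^2)$.

On $\{t>s\}$, first replace $V$ by $V_0=2\sech^2(t+\log A)$, and call the resulting form $Q_0$. Write $u=\bar u(t)+u'$, where $\bar u$ is the average in $\varphi$. Then $Q_0(u')\geq\frac12\int|\nabla u'|^2$. Extend $\bar u$ by a constant to $t<s$, which can only lower $Q_0$, and impose the single condition $\int_\R V_0\bar u=0$. By the spectrum of the Legendre operator, $Q_0(\bar u)$ then controls $\int g'^2+V_0g^2$, where $g=\bar u-a'\tanh(t+\log A)$ for some $a'\in\R$. Since $u$ vanishes on the arc $(p_3,\infty)$ and $\log p_3=O(s)$, we get $a'^2\le CsQ_0(u)$. Hence $Q_0(u)\geq\frac cs\int|\nabla u|^2+V_0u^2$. This absorbs the error $V-V_0=O(\theta^{1/2})V_0$, and (E) follows.

\smallskip\noindent\emph{Step 3: proof of (O).} The reflection $t\mapsto-t$ exchanges $A$ and $B$, and turns the arc $(1,p_3)\subset O$ into the segment $I$ of Step 1. In the reflected coordinate take $\Phi+2A(v_++v_-)$. Cut off $v_\pm$ before they reach $W_0$. Cut off $\Phi$ and $v_+$ so that they vanish at $t=s$, using a linear cutoff on $[s/2,s]$ for $v_+$. These cutoffs cost $o(\theta^2)$. By \eqref{eq:PhiPhi} and \eqref{eq:Phiv}, with $A$ and $B$ exchanged, the resulting function satisfies
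$$Q_P\le2\pi AB-2\pi A^2+o(\theta^2)\le-c\theta^2.$$
In the original coordinate it vanishes on $O$ and is supported in $\{t\geq-s\}$. A second function, with disjoint support, is $(1-|t-\log B|/s)_+$. It also vanishes on $O$, and it has $Q_P=-2\pi+o(1)$.
\end{proof}

Translate the tower so that $E\subset\{y=0\}$. Let $T$ be its quotient by $y\mapsto y+2\pi n$, with the wings cut at distance $R$ from the axis. The group $G=\Z/n$ acts on $T$ by translations.

\begin{lemma}[Spectral gap for many periods]\label{lem:tower}
Let $n\geq\theta^{-C_*}$, with $C_*$ a large absolute constant, and let $\sqrt n\le R\le10n$. Let $\mathcal H\subset H^1(T)$ be either the space of functions with zero $G$-average, or the space of $G$-invariant functions even in $y$. If $k=3$, require in addition evenness in $x$. Evenness under any other coordinate reflections preserving $T$ may also be imposed. Then there is an integer $d$ such that:
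\begin{itemize}
\item[(i)] $Q_T(u)\le-n^{-C}\|u\|_T^2$ on a $d$-dimensional subspace of $\mathcal H\cap H_0^1(T)$;
\item[(ii)] $Q_T(u)+e^{-c\sqrt n}\|u\|_T^2\geq n^{-C}\dist_{H^1}(u,\K\cap\mathcal H)^2$ on a subspace of $\mathcal H$ of codimension $d$.
\end{itemize}
In particular, the Dirichlet Jacobi operator on $\mathcal H$ has no eigenvalue in $(-n^{-C},n^{-C})$.
\end{lemma}

\begin{proof}
Write $\eps$ for any quantity of size $e^{-c\sqrt n}$, and $P_R$ for the truncation of $P$.

We first transfer Lemma \ref{lem:cell} to $P_R$. Each wing of $P$ is conformally a half-strip, with one side in $E$ and the other in $O$. By the Poincar\'e inequality, cutting off the functions in (O) changes $Q$ by at most $CR^{-1}\|u\|_*^2$. So (O) holds with functions that vanish near the cuts.

Given $u$ on $P_R$, define $\tilde u$ on $P$ by replacing $u$, beyond distance about $R/2$ in each wing, with its bounded harmonic extension. We use Neumann conditions on both sides of the wing in case (N), and the Dirichlet condition on the side $E$ in case (E). A Fourier mode of frequency $\omega\geq\frac12$ has least energy $\omega\tanh(\omega L)$ on a strip of length $L$, and $\omega$ on the half-strip. Hence $Q_P(\tilde u)\le Q_{P_R}(u)+\eps\|u\|^2$. In case (N), it follows that $Q_{P_R}(u)+\eps\|u\|^2$ controls $\int_{P_R}|\II|^2(u-f)^2$ for some $f\in\K$. Since $f$ is a Jacobi field with exponentially small Neumann data,
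$$\int_{P_R}|\nabla(u-f)|^2=Q_{P_R}(u)+\int_{P_R}|\II|^2(u-f)^2+O(\eps)\|u\|^2.$$
Thus (N) holds on $P_R$ in the form (ii). The same argument with $f=0$ applies to (E).

We now treat the spaces $\mathcal H$ without the optional symmetries. A $G$-invariant function even in $y$ is just a function on $P_R$. In this case (O) and (N) give the claim with $d=k-1$.

For zero average, complexify and decompose under $G$. Consider the functions with multiplier $e^{2i\omega}$, where $\omega=\pi j/n$ and $0<j<n$. Such a function is determined by the restrictions $u_\pm$ to $P_R$ of its even and odd parts in $y$. These are subject exactly to
$$u_-=0\ \text{ on }E,\qquad \cos\omega\;u_-=i\sin\omega\;u_+\ \text{ on }O,$$
and $Q_T$ is a multiple of $Q(u_+)+Q(u_-)$. Apply (N) to $u_+$ and (E) to $u_-$. This imposes $k$ conditions, and controls $u_-$ and $\dist(u_+,\K)$. Since $\sin\omega\geq1/n$, the condition on $O$ controls the component of $u_+$ in $\K$ as well. This gives (ii), with codimension $k$ for each multiplier.

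For (i), use the $k-1$ pairs $(u_+,u_-)=(v,0)$ with $v$ as in (O), together with
$$(u_+,u_-)=(-i\sigma\cos\omega\;b,\ \nu_y+\sigma\sin\omega\;b).$$
Here $b\geq0$ is a bump function centred on $O$, and $\nu_y$ is cut off near the ends at a cost $\eps$. By \eqref{eq:bump}, this last pair has $Q\le-\theta^C\sigma/n+\theta^{-C}\sigma^2+\eps$. Its cross terms with the other pairs are $O(\theta^{-C}\sigma)\|v\|_*$. For $\sigma=n^{-C}$ we obtain a $k$-dimensional space as in (i).

Finally we impose the optional symmetries. Since $|\II|\le n^C$, statements (i) and (ii) are equivalent, after changing $C$, to an equality of eigenvalue counts. Namely, the number of Neumann eigenvalues below $n^{-C}$ equals $\dim(\K\cap\mathcal H)$ plus the number of Dirichlet eigenvalues below $-n^{-C}$. Here $\K\cap\mathcal H$ lies within $\eps$ of a span of Neumann eigenfunctions with eigenvalues $O(\eps)$. In each parity class the first number is at least the second, by min-max. The totals over all classes agree, so equality holds in each class.

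The last assertion follows because an element of $\K$ is bounded by $n^C$ times its trace on $\partial T$.
\end{proof}

\subsection{Networks}

We work in the $(x,z)$-plane and call the lines $\{x=j\}$, $j\in\Z$, \emph{walls}. An \emph{orbit} is the set of images of a line under the group generated by the reflections in the walls. Put $\eta_m=2^{-C_0m}$, with $C_0$ to be fixed below.

A union of at most $2^m$ orbits is \emph{$(m,h)$-admissible} if the sines of the angles of its lines with the horizontal lie in $[0.4^m,0.6^m]$, and:
\begin{itemize}
\item[(L1)] two lines which are not translates of each other by $2\Z\times\{0\}$ make an angle at least $\eta_m$;
\item[(L2)] no disc of radius $\eta_m$ centred at a height in $[h,h+3\cdot0.6^m]$ meets three lines;
\item[(L3)] no disc of radius $\eta_m$ centred at height $h$ meets two lines.
\end{itemize}

Follow the lines of such a family upwards from height $h$. Those of the $i$-th orbit first meet the walls at a height below $h+2\cdot0.6^m$, and they do so in mirror pairs. At these \emph{splitting points} we stop them. We continue with the four upward rays given by \eqref{eq:bal}, for a parameter $t=t_i$. We call the $i$-th orbit the \emph{parent} of the lines containing these rays. The vertices of the resulting network are the splitting points and the crossings of rays.

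\begin{lemma}[Choice of the splittings]\label{lem:net}
There are absolute constants $C_0$ and $C_1\geq C_0$ such that, for $m$ large, the parameters $t_i$ and a height $h'\in[h+0.8^m,h+2\cdot0.8^m]$ can be chosen as follows.
\begin{itemize}
\item[(a)] The new lines are $(m+1,h')$-admissible, even with $2\eta_{m+1}$ in place of $\eta_{m+1}$.
\item[(b)] Between the heights $h$ and $h'$, exactly two rays meet at each crossing. With $\eta=2^{-C_1m}$, all angles are at least $\eta$. Edges without a common vertex are at least $\eta$ apart. Each vertex is at least $\eta$ away from the edges not containing it and from the levels $h$ and $h'$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose the $t_i$ independently and uniformly in $[0.41,0.45]$. Up to periodicity, only $2^{Cm}$ lines are relevant at heights in $[h,h+3\cdot0.8^m]$. It therefore suffices to bound the probability of each degeneracy of size $\rho$ by $2^{Cm}\rho^c$, and then to take $\rho=2^{-C'm}$ with $C'$ large. For (a) we must check that the constants do not depend on $C_0$.

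The direction of a new line has density at most $2^{Cm}$. So we may assume that each new line makes an angle at least $2^{-Cm}$ with all lines except its translates. Also, a new line through a splitting point $p$ passes within $\rho$ of a given point $q$ with probability at most
\begin{equation}\label{eq:prob}
2^{Cm}\rho/|p-q|.
\end{equation}
By (L2), splitting points are $\eta_m$ apart. We may thus assume that each of them is at distance at least $2^{-Cm}\eta_m$ from all lines except the six which pass through it by construction.

Consider three lines, at least one of them new. We bound the probability that they meet a common disc of radius $\rho$. By the previous paragraph, we may assume that no two are parallel and that no two pass by construction through the same splitting point.

Suppose first that one of the lines is new and shares its parent with neither of the others. Condition on the other parameters, and apply \eqref{eq:prob} to the crossing $q$ of the other two lines. We have $|p-q|\geq2^{-Cm}\eta_m$. If all three lines are new and the disc lies above height $h+\frac120.8^m$, we have the better bound $|p-q|\geq\frac140.8^m$, which does not involve $C_0$.

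Otherwise two of the lines have the same parent, and the third has that parent too or is old. Put the origin at one of the splitting points of this parent. The lines with this parent have the form $x=\pm a_1z+2j$ or $x=\pm a_2z+2j$, where $a_l=\cot\theta_l$. In our triple the integers $j$ are distinct. Let $D$ be the determinant with rows $(1,a,b)$, one for each line $x=az+b$. If the three lines meet a disc of radius $\rho$, then $|D|\le2^{Cm}\rho$. Now
$$D=\alpha_1a_1+\alpha_2a_2+\alpha_0,\qquad|\alpha_0|+|\alpha_1|+|\alpha_2|\geq1,$$
with coefficients independent of $t_i$. To see the lower bound, note that if all three lines are new, some $a_l$ occurs exactly once and has coefficient $\pm2(j-j')$. If the third line is an old line $x=az+b$ and both $a_l$ occur, their coefficients are $\pm(2j-b)$ and $\pm(2j'-b)$. If only one $a_l$ occurs, then $\alpha_0=\pm2(j-j')a$.

As $\theta\to0$, the functions $a_1\sin\theta$ and $a_2\sin\theta$ of $t$ converge smoothly to $1/t$ and $1/(1-t)$. The Wronskian of $1$, $1/t$ and $1/(1-t)$ does not vanish on $[0.41,0.45]$. Hence $|D|\le2^{Cm}\rho$ has probability at most $2^{Cm}\rho^{1/2}$, with a constant independent of $C_0$.

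Finally, choose $h'$ at distance $2^{-Cm}$ from the heights of all crossings of new lines. This gives (a) for $C_0$ large. Together with (L1)--(L3), the estimates above then give (b) for $C_1$ large.
\end{proof}

\subsection{The inductive step}

Let $N=(\R/2\Z)\times(\R/\Z)\times\R$, and let $\Gamma$ be the group generated by its three coordinate reflections. Put
$$\eps_m=\exp(-(5/4)^m),\qquad c_m=2^{-m^3}.$$
A \emph{stage $m$ surface of height $h$} is a compact $\Gamma$-equivariant minimal immersion $M\to N$ with the following properties.
\begin{itemize}
\item[(S1)] Its area and $|\II|$ are at most $2^{m^2}$.
\item[(S2)] Each boundary circle has a collar which is a normal graph, of $C^5$ norm at most $\eps_m$, over a flat cylinder $\sigma\times\R/\Z$. Here $\sigma\subset\{|z|\le h\}$ is a segment of length $\eta_m/10$ ending on $\{|z|=h\}$. The lines containing the upper segments are distinct and form an $(m,h)$-admissible family.
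\item[(S3)] Consider the $\Gamma$-invariant normal fields of class $H^1$. For some $d$, we have $Q_M\le-c_m\|\cdot\|_M^2$ on a $d$-dimensional space of such fields vanishing on $\partial M$, and $Q_M\geq c_m\|\cdot\|_M^2$ on a subspace of codimension $d$.
\end{itemize}
No boundary condition is imposed in the second half of (S3). A quantity is called \emph{negligible} if it is $O(2^{Cm^3}\eps_m)$.

\begin{proposition}[Adding one generation]\label{prop:step}
For $m$ large, let $M$ be a stage $m$ surface of height $h$. Then there is a stage $m+1$ surface, of height $h'\in[h+0.8^m,h+2\cdot0.8^m]$, which is $C^1$-negligibly close to $M\cup\mathcal B$. Here $\mathcal B$ is the block of towers and flat cylinders constructed in Step 1 below. It has area at most $2^{Cm}$, and every path crossing it has length at least $c(4/3)^m$.
\end{proposition}

\begin{proof}
\emph{Step 1: the block.} Take the network of Lemma \ref{lem:net}. Let $n=2^{C_2m}$ and $\delta=1/(2\pi n)$, where $C_2$ is a large integer. At each vertex we place a tower scaled by $\delta$, with mirror plane $\{y=0\}$ and with wings parallel to the edges. We use a suitably rotated Scherk tower at a crossing, and a splitting tower at a splitting point.

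We position the towers in order of increasing height. At a given vertex, planes have already been assigned to the two lower edges, starting from those in (S2). They are not parallel. So a unique translation in the $(x,z)$-plane makes them the asymptotic planes of the two lower wings. The remaining wings define the planes of the upper edges. This procedure respects the reflections in the walls.

Opposite wings of a Scherk tower are parallel. Hence a crossing adds at most $\eta^{-C}\delta$ to the displacement of each ray. A splitting multiplies the displacement by at most $\eta^{-C}$, and it occurs only once along any upward path. There are at most $\eta^{-C}$ vertices per period. Thus all planes and all axes are displaced from the network by at most $\eta^{-C}\delta$, with $C$ independent of $C_2$.

Cut the wings at distance $\delta\sqrt n$ from the axes, flatten them near the cuts, and join them by flat cylinders. Continue the cylinders down to height $h$ and up to height $h'$, and add the mirror image in $\{z=0\}$. This is $\mathcal B$. We fix $C_2$ so large that Lemma \ref{lem:tower} applies, that $n\eta_{m+1}\geq 2^m$, and that
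\begin{equation}\label{eq:scales}
\eta^{-C}\delta\ll\eta\,\delta\sqrt n,\qquad\delta\sqrt n\ll\eta^C
\end{equation}
for the constants $C$ above. From now on $C$ may depend on $C_2$.

The block has area and curvature at most $2^{Cm}$. It is invariant under the group $G$ generated by $y\mapsto y+1/n$. Its towers differ negligibly from exact ones. Flatten the collars of $M$ near $\partial M$ and attach $\mathcal B$. We obtain a smooth surface $M'$ with negligible mean curvature.

On the upper half of $\mathcal B$ define a function $\psi$ as follows. On each tower and each boundary circle it equals $(z_0-h)/(4\cdot0.6^m)$, where $z_0$ is the height of the corresponding vertex or level. On each cylinder it is affine. An edge of length $l$ rises by at most $0.6^ml$, and its cylinder has length at least $l/2$. Thus
\begin{equation}\label{eq:psi}
|\nabla\psi|\le\tfrac12,\qquad\psi=0\text{ at height }h,\qquad\psi\geq\tfrac14(4/3)^m\text{ at height }h'.
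\end{equation}
This proves the claim about paths.

\smallskip\noindent\emph{Step 2: the spectral gap.} Apply Lemma \ref{lem:tower} to one tower in each $\Gamma$-orbit, both to the $G$-invariant part and to the zero-average part. We impose evenness in $y$, and evenness in $x$ if the tower lies on a wall. Let $d'$ be the sum of all the resulting integers $d$ and of the one in (S3).

The negative spaces extend by zero to $M'$. They span a $d'$-dimensional space on which $Q_{M'}\le-\frac12c_m\|\cdot\|^2$.

On the other hand, for $u$ in a subspace of codimension $d'$ there are vectors $\xi_T$ in the $(x,z)$-plane such that
\begin{equation}\label{eq:energy}
c_m\|u\|_M^2+2^{-Cm}\sum_T\|u-\xi_T^\perp\|_T^2+\int_{\rm cylinders}|\nabla u|^2\le\mathcal E:=Q_{M'}(u)+\eps'\|u\|_{M'}^2.
\end{equation}
Here $\eps'$ is negligible and $\xi_T^\perp$ is the normal part of $\xi_T$.

Let $e$ be an edge, with unit normal $\nu_e$, joining two towers $T$ and $T'$. Comparing the averages of $u$ on the two ends of its cylinder, we get $|(\xi_T-\xi_{T'})\cdot\nu_e|^2\le2^{Cm}\mathcal E$, after enlarging $\eps'$. If $e$ starts on $\partial M$, we get instead $|\xi_T\cdot\nu_e|^2\le2^{Cm}\mathcal E/c_m$.

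The vector $\nu_e$ is constant along a ray, so these errors only add up along it. This bounds $\xi_T\cdot\nu_e$ along every old line. Two old lines meet at each splitting point, so $\xi_T$ is bounded there. This in turn bounds $\xi_T\cdot\nu_e$ along every new ray. Since each vertex lies on two rays at an angle at least $\eta$, we conclude that $|\xi_T|^2\le2^{Cm}\mathcal E/c_m$ for all $T$.

Now \eqref{eq:energy} gives $\|u\|_{M'}^2\le2^{Cm}\mathcal E/c_m$. We absorb $\eps'$ and note that $2^{-Cm}c_m\geq4c_{m+1}$ for $m$ large. Hence $M'$ satisfies (S3) with constant $2c_{m+1}$.

\smallskip\noindent\emph{Step 3: the correction.} By Step 2, the Dirichlet Jacobi operator of $M'$ on $\Gamma$-invariant fields has no eigenvalue in $(-c_{m+1},c_{m+1})$. Properties (S1) and (S2), with interior estimates for minimal surfaces, show that $M'$ has bounded $C^4$ geometry at scale $2^{-Cm^2}$. By Schauder theory, the inverse from $C^{0,1/2}$ to $C^{2,1/2}$ therefore has norm at most $2^{Cm^3}$. The quadratic remainder of the mean curvature operator has constant at most $2^{Cm^2}$.

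The contraction principle now gives a $\Gamma$-invariant field $u$, negligible in $C^{2,1/2}$ and zero on $\partial M'$, whose graph is minimal. This graph satisfies (S1) and (S3) at stage $m+1$.

\smallskip\noindent\emph{Step 4: the new collars.} It remains to prove (S2). Note that $\eps_{m+1}$ is much smaller than our bound on $u$.

Fix $\tau\in G$, and put $w=\tau^*u-u$ on the upper half of $\mathcal B$. This field has zero $G$-average, is invariant under the wall reflections, and vanishes at height $h'$. Let $Q'$ be the Hessian of the area of normal graphs over $\mathcal B$, averaged along the segment from $u$ to $\tau^*u$. Both graphs are minimal, so $Q'(w,\phi)=0$ for all $\phi\in H_0^1(\mathcal B)$. The form $Q'$ is symmetric, and it differs negligibly from $Q$ on each piece. On the cylinders it has the form $\int a(\nabla\cdot,\nabla\cdot)$, with $a$ negligibly close to the identity.

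We claim that $Q'_T(w)\geq0$ on every tower. Apply Lemma \ref{lem:tower} to the zero-average space, for which $\K\cap\mathcal H=0$. The form $Q'_T$ is negative definite on a $d$-dimensional space $\mathcal V\subset H_0^1(T)$, and positive definite on a subspace of codimension $d$. Moreover $w$ is $Q'_T$-orthogonal to $\mathcal V$. If $Q'_T(w)<0$, then $Q'_T$ would be negative definite on the $(d+1)$-dimensional space $\mathcal V+\R w$. This is impossible, and the claim follows.

Let $\chi=\chi_0e^\psi$, where $\chi_0$ is independent of $y$ and increases from $0$ to $1$ within distance $\eta/4$ of the lower boundary. Since $\chi$ is constant on each tower, the claim gives
$$0=Q'(w,\chi^2w)\geq\int_{\rm cylinders}a\big(\nabla w,\nabla(\chi^2w)\big).$$
On each $y$-circle of a cylinder, $w$ has mean zero, so that $\int w^2\le(2\pi)^{-2}\int|\partial_yw|^2$. By \eqref{eq:psi} we can absorb the term containing $\nabla\psi$, and we get
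$$\int_{\rm cylinders}\chi^2|\nabla w|^2\le C\int|\nabla\chi_0|^2e^{2\psi}w^2\le2^{Cm}.$$

Write $\omega$ for any quantity bounded by $2^{Cm}\exp(-c(4/3)^m)$. Consider a top cylinder, and let $r$ be the distance to its upper boundary. By Lemma \ref{lem:net}(a), it contains $\{r\le\eta_{m+1}\}$. We have shown that $\|w\|_{H^1}\le\omega$ on this set, for every $\tau\in G$.

The function $f=\partial_yu$ solves the linearised minimal surface equation there, and it vanishes at $r=0$. It is within $\omega$, in $L^2$, of its $G$-average. That average has period $1/n$ and mean zero on each $y$-circle. Put $F(\rho)=\int_{\{r<\rho\}}|\nabla f|^2$. For $\rho\le\eta_{m+1}$ we obtain
$$\int_{\{r<\rho\}}f^2\le Cn^{-2}F(\rho)+\omega.$$
The Caccioppoli inequality then gives $F(\rho)\le\frac12F(\rho+C/n)+\omega$. We iterate this $cn\eta_{m+1}\geq c2^m$ times. It follows that $\|f\|_{H^1}\le\omega$ on $\{r<\eta_{m+1}/2\}$.

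Elliptic estimates, after odd reflection across $r=0$, give $\|\partial_yu\|_{C^6}\le\omega$ on $\{r<\eta_{m+1}/5\}$. The minimal surface equation gives the same bound for $\partial_r^2u$ in $C^5$. Hence $u$ is within $\omega$, in $C^5$, of a function $br$ with $b$ negligible. For $m$ large we have $\omega\ll\eps_{m+1}$. The collar is therefore a graph of norm at most $\eps_{m+1}$ over a negligibly tilted cylinder.

The resulting lines differ from those of Lemma \ref{lem:net} by a shift of at most $\eta^{-C}\delta$ and a negligible tilt. By \eqref{eq:scales}, and the room left in Lemma \ref{lem:net}(a) and in \eqref{eq:bal}, they are $(m+1,h')$-admissible.
\end{proof}

We now pass to the limit.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $m_0$ large. Take the Scherk tower with $\sin\theta=2^{-m_0}$, centred at the origin and scaled to have period $2^{-C_2m_0}$. Cut its wings at $|x|=1/2$. This is a stage $m_0$ surface. Indeed, its upper lines form a single admissible orbit. Property (S3) follows from Lemma \ref{lem:tower}, since $\K$ contains no nonzero function even in both $x$ and $z$.

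Apply Proposition \ref{prop:step} repeatedly, and call the blocks $\mathcal B_m$, for $m\geq m_0$. The heights increase to a finite limit $h_\infty$. The negligible corrections are summable, so the immersions converge locally in $C^1$, and the limit is a smooth minimal immersion $M_\infty\to N$. The part corresponding to $\mathcal B_m$ is negligibly close to $\mathcal B_m$. Hence $M_\infty$ is properly immersed in $\{|z|<h_\infty\}$.

A divergent path in $M_\infty$ crosses infinitely many blocks, and crossing the $m$-th takes length at least $c(4/3)^m$. So $M_\infty$ is complete.

We show that it is embedded. Consecutive blocks lie on opposite sides of a common level, and the cylinders meeting that level are separated there by (L3). Together with Lemma \ref{lem:net}(b) and \eqref{eq:scales}, this has the following consequence. Two points of $\mathcal B_m\cup\mathcal B_{m+1}$ at distance less than $2^{-Cm}$ either lie in the same tower, or lie in a common almost flat graph. The same holds for the initial tower and the first block. Since the corrections are negligible, any double point of $M_\infty$ must come from a single tower.

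Over such a tower $T$, the surface $M_\infty$ is the normal graph of a field $u$. This field is negligible in $C^{2,1/2}$ by elliptic regularity, and it has the symmetries of $T$ that lie in $\Gamma$. By the last assertion of Lemma \ref{lem:tower}, for $s\in[0,1]$ there is a unique minimal graph over $T$ with these symmetries, with boundary values $su|_{\partial T}$, and with norm at most $2^{-Cm}$. These graphs are negligible, depend continuously on $s$, and join the embedded tower $T$ to the graph of $u$.

Suppose there were a first $s$ with a double point. The wings are isolated near $\partial T$, so all double points are interior. At a double point the two sheets cannot cross, since they would then intersect for slightly smaller $s$. By the maximum principle they coincide locally. The set of double points is thus open and closed in $T$, and it reaches $\partial T$. This is a contradiction, so $M_\infty$ is embedded.

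Let $\Sigma$ be the preimage of $M_\infty$ in $\R^3$. It is complete, embedded, doubly periodic, and proper in $\{|z|<h_\infty\}$. It is connected, because every edge is joined downwards to a lift of the initial tower, and neighbouring lifts are joined at the first splitting points. The rays in the $m$-th network, with their translates, pass over every value of $x$. Hence every point of $\{z=\pm h_\infty\}$ lies in $\overline\Sigma$.

Finally, fix $p$ in the initial tower. For $R\geq1$, the ball $B_R^\Sigma(p)$ meets only blocks with $(4/3)^m\le CR$, and their total area in $N$ is at most $CR^C$. It also meets at most $CR^2$ period cells. This gives the polynomial area bound. A dilation by $1/h_\infty$ finishes the proof.
\end{proof}

\begin{thebibliography}{MPR21}

\bibitem[AM26]{AM26} S. Aryan and A. D. McWeeney, \emph{On the Calabi--Yau conjectures for minimal hypersurfaces in higher dimensions}, arXiv:2602.16048.

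\bibitem[Cal66]{Cal66} E. Calabi, \emph{Problems in differential geometry}, Proc. U.S.--Japan Seminar in Differential Geometry (Kyoto, 1965), Nippon Hyoronsha, 1966, p.~170.

\bibitem[CT]{CT} H. Chen and M. Traizet, \emph{Gluing Karcher--Scherk saddle towers I: triply periodic minimal surfaces}, J. Reine Angew. Math. (2024).

\bibitem[CM08]{CM08} T. H. Colding and W. P. Minicozzi II, \emph{The Calabi--Yau conjectures for embedded surfaces}, Ann. of Math. 167 (2008), 211--243.

\bibitem[Flo26]{Flo26} E. Florit-Simon, \emph{Equivalence of intrinsic and extrinsic area bounds for minimal surfaces}, arXiv:2605.06468.

\bibitem[HM90]{HM90} D. Hoffman and W. H. Meeks III, \emph{The strong halfspace theorem for minimal surfaces}, Invent. Math. 101 (1990), 373--377.

\bibitem[JX80]{JX80} L. P. Jorge and F. Xavier, \emph{A complete minimal surface in $\R^3$ between two parallel planes}, Ann. of Math. 112 (1980), 203--206.

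\bibitem[Kap97]{Kap97} N. Kapouleas, \emph{Complete embedded minimal surfaces of finite total curvature}, J. Differential Geom. 47 (1997), 95--169.

\bibitem[Kar88]{Kar88} H. Karcher, \emph{Embedded minimal surfaces derived from Scherk's examples}, Manuscripta Math. 62 (1988), 83--114.

\bibitem[MP11]{MP11} W. H. Meeks III and J. P\'erez, \emph{The classical theory of minimal surfaces}, Bull. Amer. Math. Soc. 48 (2011), 325--407.

\bibitem[MPR21]{MPR21} W. H. Meeks III, J. P\'erez and A. Ros, \emph{The embedded Calabi--Yau conjecture for finite genus}, Duke Math. J. 170 (2021).

\bibitem[MR06]{MR06} W. H. Meeks III and H. Rosenberg, \emph{The minimal lamination closure theorem}, Duke Math. J. 133 (2006), 467--497.

\bibitem[MR91]{MR91} S. Montiel and A. Ros, \emph{Schr\"odinger operators associated to a holomorphic map}, Lecture Notes in Math. 1481, Springer, 1991, 147--174.

\bibitem[Nad96]{Nad96} N. Nadirashvili, \emph{Hadamard's and Calabi--Yau's conjectures on negatively curved and minimal surfaces}, Invent. Math. 126 (1996), 457--465.

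\bibitem[Tra96]{Tra96} M. Traizet, \emph{Construction de surfaces minimales en recollant des surfaces de Scherk}, Ann. Inst. Fourier 46 (1996), 1385--1442.

\bibitem[Tra12]{Tra12} M. Traizet, \emph{A minimal surface with unbounded curvature}, Math. Ann. (2012).

\bibitem[Yau00]{Yau00} S.-T. Yau, \emph{Review of geometry and analysis}, Asian J. Math. 4 (2000), 235--278.

\end{thebibliography}

\end{document}
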